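# The Baum–Connes conjecture for all algebraic groups over local function fields

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Locally compact groups are assumed second countable, and C\*-algebras separable. A group $H$ *satisfies BC for $A$* if the assembly map $K_*^{\rm top}(H;A)\to K_*(A\rtimes_rH)$ is bijective. We say that $H$ *satisfies twisted BC* if this holds for every action of $H$ on the compact operators $\mathbb K$ of any separable Hilbert space. This includes the Baum–Connes conjecture itself, where $A=\mathbb C$.

**Previous results.** The conjecture is known for amenable groups (Higson–Kasparov [HK]) and for reductive groups over local fields (Lafforgue [L]). Chabert, Echterhoff and Nest [CEN] proved it for all linear algebraic groups over local fields of characteristic zero. Adelic versions appear in [BMP] for reductive groups and in [CEO] for number fields.

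In characteristic $p$, Echterhoff, Li and Nest [ELN] obtained a conditional criterion. It assumes a Levi decomposition, a unipotent radical $\exp\mathfrak n$ of nilpotence length less than $p$, and BC for the stabilizers in the dual of that radical. They verified it for several families, including the Jacobi groups for $p>2$, and posed the general case as an open problem. Solleveld [So] extended the structure theory underlying Lafforgue's theorem to groups with trivial split unipotent radical. To my knowledge, the general problem has remained open. We solve it.

**Theorem A.** *Let $k$ be a local field of characteristic $p>0$ and let $\mathbf G$ be any group scheme of finite type over $k$. Then $\mathbf G(k)$ satisfies twisted BC. So does every locally compact group containing $\mathbf G(k)$ as a closed normal subgroup with amenable quotient.*

There is no hypothesis on $p$, on Levi factors, or on the unipotent radical.

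**Corollary B.**

1. *The Baum–Connes conjecture holds for every linear algebraic group over every local field.*
2. *For every linear algebraic group $\mathbf G$ over a global function field, the adelic group $\mathbf G(\mathbb A)$ satisfies twisted BC.*
3. *If a linear algebraic group $\mathbf G$ over a local function field $k$ acts on a $k$-variety $\mathbf X$, then $\mathbf G(k)$ satisfies BC for $C_0(\mathbf X(k))$.*

**Method.** As in Duflo [D] and [CEN], we remove abelian normal subgroups by Mackey analysis. Two obstacles arise in characteristic $p$.

First, the Mackey cocycles, and hence the affine actions that occur, need not be algebraic. We allow arbitrary cocycles and prove that the relevant actions become algebraic after an inseparable restriction of scalars (§6). This statement is in the spirit of Borel–Tits [BT].

Second, restriction of scalars destroys induction on dimension. For example, let $SL_2(k)$ act on $\mathfrak{sl}_2(k)$ by $g\cdot\xi=g\xi g^{-1}-\frac{dg}{dt}g^{-1}$. The stabilizer of $0$ is $SL_2(k^p)\cong SL_2(k)$. We therefore work in a larger class of topological groups (§4), with an invariant that does decrease. We never need the unitary dual of the unipotent radical, nor that this radical is type I.

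The published results we use are stated in §2. Apart from [ELN], references are quoted from memory.

## 2. Results used

Fix $k$ as in Theorem A and an algebraic closure $\bar k$. We freely use the open mapping theorem for locally compact groups. We also use Glimm's theorem [ELN, Thm. 2.1]: all orbits in a second countable locally compact Hausdorff $H$-space are locally closed if and only if all maps $H/H_x\to Hx$ are homeomorphisms.

### K-theory

**(K1)** [HK] Amenable groups satisfy BC for all coefficients.

**(K2)** [CEO, Thm. 2.1] Let $N$ be closed and normal in $H$. Suppose that the preimage of every compact subgroup of $H/N$ satisfies BC for $A$. Then $H$ satisfies BC for $A$ if and only if $H/N$ satisfies BC for $A\rtimes_rN$. Here the natural twisted action is replaced by a Morita equivalent ordinary action, which does not change the spectrum as an $H$-space.

**(K3)** [ELN, Cor. 2.6] Let an exact group $H$ act on a type I algebra $A$ with totally disconnected Hausdorff spectrum. If the orbits in $\widehat A$ are locally closed and all stabilizers satisfy twisted BC, then $H$ satisfies BC for $A$. (The condition on strata in [ELN] is automatic: a Hausdorff open image of a locally compact totally disconnected space is totally disconnected.)

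**(K4)** [L, Cor. 0.0.3, Prop. 4.1.2] Let a unimodular group $H$ act continuously, properly and isometrically on a Bruhat–Tits building. Let $K$ be the stabilizer of a point $o$ and put $\ell(g)=\operatorname{dist}(o,go)$. Suppose there is a continuous $K$-bi-invariant function $\phi:H\to(0,1]$ with
$$\phi(1)=1,\qquad \phi(g^{-1})=\phi(g),\qquad \int_K\phi(g\kappa g')\,d\kappa=\phi(g)\phi(g'),$$
and with $\phi\,(1+\ell)^{-t}\in L^2(H)$ for large $t$. Then $H$ satisfies BC for $\mathbb C$.

**(K5)** [CEN, Prop. 2.7] If every central extension of $H$ by $\mathbb T$ satisfies BC for $\mathbb C$, then $H$ satisfies twisted BC.

### Algebraic groups

**(G1)** [BZ, §6] For an action of a linear algebraic group $\mathbf G$ on a $k$-variety $\mathbf X$, the $\mathbf G(k)$-orbits in $\mathbf X(k)$ are locally closed. In particular, algebraic homomorphisms have closed image on $k$-points. If $\mathbf X$ is smooth and connected, every nonempty open subset of $\mathbf X(k)$ is Zariski dense.

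**(G2)** [M, Ch. I], [HM] Let $\mathbf S$ be simply connected and $k$-simple. If it is anisotropic, $\mathbf S(k)$ is compact. If it is isotropic, then:

- $\mathbf S(k)$ is perfect and nonamenable, and is generated by the $k$-points of the unipotent radicals of two opposite minimal parabolics;
- its proper normal subgroups are central, and its centre is finite of order prime to $p$;
- matrix coefficients of unitary representations without invariant vectors vanish at infinity (Howe–Moore).

**(G3)** (Conrad–Gabber–Prasad) Let $\mathbf G$ be smooth, connected, affine and perfect. Let $\mathbf U$ be its largest smooth connected unipotent normal $k$-subgroup, and put $\mathbf P=\mathbf G/\mathbf U$.

(a) There is a $k$-split subgroup $\mathbf U_s\subset\mathbf U$, normal in $\mathbf G$, such that $\mathbf U/\mathbf U_s$ is central in $\mathbf G/\mathbf U_s$. Indeed, the quotient of $\mathbf U$ by its maximal split subgroup is wound, tori act trivially on wound groups, and $\mathbf G$ is generated by tori [CGP, B.3.4, B.4.4, A.2.11].

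(b) There is a surjection with central kernel
$$\pi:\prod_i R_{k_i/k}\mathbf P_i\to\mathbf P,$$
where $k_i/k$ is finite and $\mathbf P_i$ is simply connected absolutely simple, basic exotic, or basic non-reduced. For each $i$ there are a finite purely inseparable extension $K_i/k_i$, a simply connected absolutely simple $K_i$-group $\mathbf R_i$, and a surjection $(\mathbf P_i)_{K_i}\to\mathbf R_i$. Its kernel on geometric points is unipotent, and it induces a bijection $\mathbf P_i(k_i)\to\mathbf R_i(K_i)$.

Part (b) holds in every characteristic because $[k:k^p]=p$. See [CGP, Thm. 10.2.1 and §§7.3, 9.9, 10.1], summarized in [Co, §2.3].

## 3. Tame representations and active modules

A **base** is a group $S=\mathbf S(k)/Z$, where $\mathbf S$ is simply connected semisimple with all $k$-simple factors isotropic, and $Z$ is central. We allow $\mathbf S=1$. The presentation is part of the data, and $\dim S:=\dim\mathbf S$.

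A homomorphism between the $\bar k$-points of affine algebraic groups is a **$p$-homomorphism** if it becomes algebraic after composition with a power of Frobenius. These maps are closed under composition. The inverse of a bijective one is again one, since a purely inseparable isogeny divides a power of Frobenius. Consequently, a $p$-homomorphism killing the kernel of a surjective $p$-homomorphism descends to a $p$-homomorphism.

A continuous representation of $\mathbf G(k)$ on a finite-dimensional $k$-space $E$ is **tame** if $E\otimes_k\bar k$ has an invariant filtration whose factors extend to $p$-homomorphisms $\mathbf G(\bar k)\to GL_n(\bar k)$. Tameness is preserved by duals and by *arbitrary continuous extensions*. For smooth connected $\mathbf G$, Zariski density shows that it is a condition on the composition factors, so it also passes to subquotients. A representation of a base is tame if its pullback to $\mathbf S(k)$ is.

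Let $F=k^{p^e}$. A tame representation remains tame when regarded as an $F$-space, with $F$ identified with $k$ by Frobenius. This is because $E\otimes_F\bar k$ has a filtration with factors $E\otimes_k\bar k$.

Fix a base $S$.

**Lemma 3.1.** *Let $(\rho,E)$ be a tame representation of $\mathbf S(k)$ and $\lambda$ a $k$-cocharacter of $\mathbf S$. For every sufficiently large power $q$ of $p$, there is a grading $E=\bigoplus_{n\in\mathbb Z}E_n$ such that $\rho(\lambda(s)^q)$ acts on $E_n$ by $s^n$ for all $s\in k^\times$.*

*Proof.* The commuting operators $\rho(\lambda(s))$ decompose $E\otimes\bar k$ into generalized eigenspaces. By tameness, the eigencharacters are $s\mapsto s^a$ with $a\in\mathbb Z[1/p]$. Taking $q$-th powers kills the unipotent parts and clears the denominators. The eigenvalues then lie in $k$, so the eigenspaces are defined over $k$. ∎

An *$S$-module* is a locally compact abelian group with a continuous action of $S$. It is **trivial** if the action is trivial. It is **active** if it is a finite topological direct sum of modules that are nontrivial, simple as abstract $\mathbb Z[S]$-modules, and underlie tame representations.

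**Lemma 3.2.** *Every nontrivial irreducible tame representation $(\rho,V)$ of $S$ is active.*

*Proof.* Choose a cocharacter $\lambda$ defining opposite minimal parabolics. Write $U^\pm$ and $C$ for the $k$-points of their unipotent radicals and their common Levi subgroup. Replacing $\lambda$ by a multiple, assume that $\lambda(s)$ acts on $V_j$ by $s^j$.

For $u\in U^+$ we have $\lambda(s)u\lambda(s)^{-1}\to1$ as $s\to0$. By continuity, $\rho(u)-1$ strictly raises weights. Likewise it strictly lowers them for $u\in U^-$. Since $U^\pm$ generate $\mathbf S(k)$, more than one weight occurs. Since $\det\rho=1$, the top weight $n$ is positive.

The space $V^{U^+}$ is graded. If $0\ne v\in V^{U^+}\cap V_j$, then $U^-CU^+v\subset\bigoplus_{i\le j}V_i$. The big cell $U^-CU^+$ is dense, so irreducibility forces $j=n$. Thus $V^{U^+}\subset V_n$.

Let $R$ be the image of $\mathbb Z[S]$ in $\operatorname{End}_kV$. Let $r\in R$ be a nonzero product of operators $\rho(u)-1$, $u\in U^+$, of maximal length. Then $rV\subset V^{U^+}$, so
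$$s^nr=\rho(\lambda(s))r\in R\qquad(s\in k^\times).$$
Write $n=p^en'$ with $p\nmid n'$, and put $F=k^{p^e}$. The elements $s^n$ form an unbounded open subgroup of $F^\times$. Their additive span is an unbounded open subring of $F$, hence is $F$. So $Fr\subset R$.

The space $V$ is the sum of the $k$-multiples of one simple $F[S]$-submodule. Hence it is isotypic semisimple over $F$, and the algebra $FR$ is simple. The ideal of $FR$ generated by $r$ lies in $R$, so $R=FR$. The simple $F[S]$-summands of $V$ are therefore simple over $\mathbb Z[S]$. They are nontrivial, and they are tame by the remark on restriction of scalars. ∎

**Lemma 3.3.** *Let $V$ be active.*

1. *Every invariant subgroup of $V$ is closed and active, with active quotient.*
2. *An $S$-module that injects continuously and equivariantly into $V$ is active.*
3. *The Pontryagin dual $\widehat V$ is active.*
4. *Every continuous equivariant homomorphism $f$ from $V$ to an $S$-module has closed, active image.*

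*Proof.* An abstract $S$-homomorphism between active modules has finitely generated, hence $\sigma$-compact, graph. It is therefore Borel, and so continuous.

By semisimplicity, an invariant subgroup of $V$ is the image of an idempotent endomorphism, and so is closed. Both it and the quotient are abstractly isomorphic to partial sums of $V$. Automatic continuity and the open mapping theorem give (1) and (2).

The Pontryagin dual of a $k$-linear representation is its contragredient, so Lemma 3.2 gives (3).

For (4), we may assume that $f$ has dense image. Then $\widehat f$ is injective, and is a closed embedding by (1) and (3). By duality, $f$ is surjective. ∎

**Lemma 3.4.** *Let $V$ be a nontrivial irreducible tame representation of $\mathbf S(k)$, and let $M\subset\mathbf S(k)$ be a Zariski dense subgroup. Then $V|_M$ is a direct sum of nontrivial irreducible $k$-representations.*

*Proof.* The image $A$ of $k[\mathbf S(k)]$ is a simple algebra. Embed its centre $K$ in $\bar k$ over $k$. The simple module of $A\otimes_K\bar k$ is a composition factor of $V\otimes_k\bar k$. It extends to a $p$-homomorphism, so it stays irreducible on $M$. By Burnside's theorem, $M$ spans $A$ over $K$.

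Thus $V$ is the sum of the $K$-multiples of one simple $k[M]$-submodule. If this submodule were trivial, then $A=K$, and the perfect group $\mathbf S(k)$ would act trivially. ∎

## 4. Layered groups

**Definition.** A **layered group** is a locally compact group $L$ with closed normal subgroups
$$1=N_0\subset N_1\subset\dots\subset N_r=N$$
and an identification of $L/N$ with a base $S$, subject to the following condition. Each *layer* $N_i/N_{i-1}$ is killed by $p$, is centralized by $N$, and is a trivial or active $S$-module.

We call $N$ the *kernel*. The **complexity** of $L$ is $(\dim S,h)$, where $h$ is the number of layers with nontrivial action. Complexities are ordered lexicographically.

It is essential that $h$ counts layers and not simple summands. The number of simple summands can grow on restriction from $SL_2(k)$ to $SL_2(k^p)$.

The kernel is nilpotent. By (G2) it is the largest normal subgroup of $p$-power exponent, so it is characteristic. A base has a cocompact amenable subgroup and is therefore exact. Since exactness passes to extensions [KW], any group with a closed normal layered subgroup and amenable quotient is exact.

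**Lemma 4.1.** *Let $L$ be layered as above.*

1. *Let $B\subset N$ be a closed subgroup normalized by a closed subgroup of $L$ that maps onto $S$. Then the factors of the series $B\cap N_i$ are trivial or active, and at most $h$ are nontrivial.*
2. *If $B\subset N$ is closed and normal in $L$, then the series $\overline{N_iB}/B$ makes $L/B$ layered, without increasing the complexity.*

*Proof.* In (1), each factor injects continuously into the corresponding layer, so Lemma 3.3(2) applies. In (2), each old layer has dense image in the new one, so Lemma 3.3(4) applies. ∎

Write $L\preceq H$ if there is a finite chain of closed subgroups from $L$ to $H$, each normal in the next with amenable quotient.

**Lemma 4.2.** *The closed derived series of a layered group $L$ stabilizes at a topologically perfect group $L^\infty$. It is layered with the same base and no greater complexity. Every continuous homomorphism from $L^\infty$ to an amenable group is trivial. If $L\preceq H$, then $L^\infty$ is normal in $H$ with amenable quotient.*

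*Proof.* Each term $D^jL$ maps onto the perfect group $S$. So $L/D^jL$ is a quotient of $N$, and has derived length at most $r$. The series therefore stabilizes, and Lemma 4.1(1) applies to $L^\infty\cap N$.

Consider a continuous homomorphism from a simple factor $\mathbf S_i(k)$ to an amenable group $A$. If $L^2(A)$ had no invariant vector, Howe–Moore would make the homomorphism proper, contradicting amenability. So the image is relatively compact. Applying Howe–Moore to the finite-dimensional representations of its closure shows that the image is trivial.

Now let $f:L^\infty\to A$ be continuous with $A$ amenable. We may assume that the image is dense. By the previous paragraph, $A/\overline{f(N\cap L^\infty)}$ is trivial. So $A$ is nilpotent and topologically perfect, hence trivial.

Finally, whenever $L^\infty$ is normal with amenable quotient in some group, it is the smallest closed normal subgroup with that property. It is then invariant under all topological automorphisms. The last assertion follows by induction along the chain. ∎

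**Lemma 4.3.** *Suppose $N\ne1$ and $N\cap Z(L)=1$. Then there is a closed active subgroup $V\subset Z(N)$, invariant under all topological automorphisms of $L$, such that $L/V$ has at most $h-1$ nontrivial layers.*

*Proof.* Let $V$ be the sum of all closed, nontrivial, abstractly simple $S$-submodules of $Z(N)$. It is invariant under topological automorphisms of $L$.

Each such submodule injects into a layer, so it is active. Intersecting with the series $N_i$ shows that the length of any direct sum of them is bounded by the total length of the active layers. Thus $V$ is a finite direct sum of them. By Lemma 3.3(4), it is closed and active.

The first nonzero term of the series is not central in $L$. It is therefore active and contained in $V$. This layer disappears in the series of Lemma 4.1(2). ∎

## 5. Algebraic groups are layered up to an amenable quotient

For an affine algebraic group $A$ over $\bar k$, let $s(A)$ be its dimension modulo its solvable radical. This number is unchanged by surjective $p$-homomorphisms with solvable kernel.

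**Proposition 5.1.** *Let $\mathbf G$ be an affine $k$-group scheme of finite type. Then $\mathbf G(k)$ has a closed, normal, topologically perfect, layered subgroup $M$ with amenable quotient. If $S$ is its base, then:*

1. *every $k[M]$-composition factor of a tame representation of $\mathbf G(k)$ is a tame representation of $S$;*
2. *the Zariski closure $\overline M\subset\mathbf G(\bar k)$ satisfies $s(\overline M)=\dim S$.*

*Proof.* Replace $\mathbf G$ by the identity component of the Zariski closure of $\mathbf G(k)$, and then by the last term of its derived series. On $k$-points, these steps pass to normal subgroups with finite or abelian quotients. By Lemma 4.2, we may therefore assume that $\mathbf G$ is as in (G3), whose notation we use.

*The base.* Put $\mathbf Q_i=R_{k_i/k}\mathbf P_i$. Since $[K_i:K_i^p]=p$, the maximal separable subextension of $K_i/k$ is $K_i^{p^e}$ for some $e$. Transport $\mathbf R_i$ to this field by Frobenius and restrict scalars to $k$. This gives a simply connected $k$-simple group $\mathbf S_i$.

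Reduce $k_i\otimes_k\bar k$ modulo its nilradical, apply the maps of (G3)(b), and then apply Frobenius. The result is a surjective $p$-homomorphism
$$f_i:\mathbf Q_i(\bar k)\to\mathbf S_i(\bar k)$$
with unipotent kernel. It restricts to a topological isomorphism $\mathbf Q_i(k)\cong\mathbf S_i(k)$.

Let $\mathbf Q$, $\mathbf S$ and $f$ be the products over those $i$ for which $\mathbf S_i$ is isotropic. Then $S=\pi(\mathbf Q(k))$ is closed in $\mathbf P(k)$ by (G1). It is a central quotient of $\mathbf S(k)$, so it is a base.

*Lifting the base.* If $\mathbf A\to\mathbf B$ is a central quotient, the commutator descends to a morphism $\mathbf B\times\mathbf B\to\mathbf A$. So the image of $\mathbf A(k)$ contains $[\mathbf B(k),\mathbf B(k)]$.

The map $\mathbf G(k)\to(\mathbf G/\mathbf U_s)(k)$ is onto because $\mathbf U_s$ is split. By (G3)(a), the closed image $I$ of $\mathbf G(k)$ in $\mathbf P(k)$ therefore contains the commutator subgroup of $\mathbf P(k)$. In particular, it contains $S$. In the chain
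$$S\ \triangleleft\ I\cap\pi\Big(\prod_i\mathbf Q_i(k)\Big)\ \triangleleft\ I,$$
the first quotient is compact by (G2), and the second is abelian. Hence the preimage $M_0$ of $S$ satisfies $M_0\preceq\mathbf G(k)$ and $M_0/\mathbf U(k)=S$.

*Property (1) for $M_0$.* The normal subgroup $\mathbf U(k)$ has $p$-power exponent. By Kolchin's theorem it acts trivially on every irreducible finite-dimensional $k$-representation of $M_0$.

An irreducible $p$-homomorphism of $\mathbf G(\bar k)$ factors through $\mathbf P(\bar k)$. The composition factors of its pullback to $\mathbf Q(\bar k)$ kill the unipotent normal subgroup $\ker f$. They therefore descend to $p$-homomorphisms of $\mathbf S(\bar k)$. The Jordan–Hölder theorem now gives (1) for $M_0$.

*The layers.* Embed $\mathbf G$ in $GL(E)$. Choose an invariant flag $(E_j)$ on whose factors $\mathbf U$ acts trivially, and put
$$\mathfrak n_i=\{T:TE_j\subset E_{j-i}\text{ for all }j\},\qquad U_i=\mathbf U(k)\cap(1+\mathfrak n_i)\quad(i\ge1).$$
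The map $u\mapsto u-1$ injects $U_i/U_{i+1}$ continuously and equivariantly into the algebraic representation $\mathfrak n_i/\mathfrak n_{i+1}$. Pull back a $k[M_0]$-composition series of this representation. By (1) and Lemmas 3.2 and 3.3(2), the resulting factors are trivial or active. So $M_0$ is layered.

Take $M=M_0^\infty$. It maps onto $S$, so (1) holds for $M$. Its Zariski closure maps onto $\pi(\mathbf Q(\bar k))$ with unipotent kernel. Thus $s(\overline M)=s(\mathbf Q(\bar k))=\dim\mathbf S$. ∎

## 6. Automatic algebraicity

**Proposition 6.1.** *Let $\mathbf S$ be as in the definition of a base, and let $\rho:\mathbf S(k)\to GL_n(k)$ be tame. There exist:*

- *a smooth connected affine $k$-group $\mathbf J$ with a topological decomposition $\mathbf J(k)=\mathbf S(k)\times C$, where $C$ is finite;*
- *an algebraic $k$-representation $\mathbf J\to GL_n$ extending $\rho$;*
- *a $p$-homomorphism $\theta:\mathbf J(\bar k)\to\mathbf S(\bar k)$ with solvable kernel, extending the projection $\mathbf J(k)\to\mathbf S(k)$.*

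*Proof.* **Step 1: enough tangent directions.** Fix a maximal split torus, and consider the relative roots $a$ such that $2a$ is not a root. The root group of such an $a$ has a torus-equivariant parametrization $u_a$ by the vector group $\mathfrak u_a\subset\mathfrak s=\operatorname{Lie}\mathbf S$, with differential the inclusion [Bo, §21].

We claim that the vectors $\operatorname{Ad}(g)\xi$, with $g\in\mathbf S(k)$ and $\xi$ in one of these $\mathfrak u_a$, generate $\mathfrak s$ additively. Their additive span is a $k$-subspace. By Zariski density it is $\mathbf S$-invariant, hence an ideal.

Over $\bar k$, this ideal contains the highest root space of each simple factor, because every $k$-simple factor is isotropic. So it contains all long root spaces. If $\alpha,\beta$ are adjacent simple roots with $\alpha$ long and $\beta$ short, then $[e_\alpha,e_\beta]=\pm e_{\alpha+\beta}$ and $\alpha+\beta$ is short. So it contains all root spaces. It then contains the coroot vectors $[e_\alpha,e_{-\alpha}]$. These span the Lie algebra of the maximal torus because $\mathbf S$ is simply connected. This proves the claim.

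**Step 2: curves on which $\rho$ is algebraic.** For each $a$, choose a cocharacter $\lambda_a$ of the split torus with $\langle a,\lambda_a\rangle>0$. Multiply these by suitable powers of $p$. By Lemma 3.1, we may assume that each $\rho\circ\lambda_a$ is algebraic and that
$$\langle a,\lambda_a\rangle=p^en_a,\qquad p\nmid n_a,$$
with the same $e$ for all $a$.

Put $F=k^{p^e}$ and $\mathcal S=R_{k/F}\mathbf S$. Let $\rho':\mathcal S(F)=\mathbf S(k)\to GL_n(F)$ be obtained by raising the entries of $\rho$ to the power $p^e$. Let $\Gamma$ be its graph.

For $g\in\mathbf S(k)$ and $\xi\in\mathfrak u_a$, the formula
$$\gamma(y)=g\,u_a\big((y^{n_a}-1)\xi\big)\,g^{-1}$$
defines an $F$-morphism $\mathbb G_m\to\mathcal S$. It has $\gamma(1)=1$ and derivative $n_a\operatorname{Ad}(g)\xi$ at $1$. For $y=s^{p^e}\in F^\times$,
$$\gamma(y)=g\,\lambda_a(s)u_a(\xi)\lambda_a(s)^{-1}u_a(-\xi)\,g^{-1}.$$
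So the entries of $\rho(\gamma(y))$ are Laurent polynomials in $s$ over $k$. Hence the entries of $\rho'(\gamma(y))$ are Laurent polynomials in $y$ over $F$.

**Step 3: the Zariski closure of the graph.** Let $D=\dim\mathcal S$. By Step 1, we can choose $D$ such curves whose derivatives form an $F$-basis of $\mathfrak s=\operatorname{Lie}\mathcal S$. Multiplying their graphs gives an $F$-morphism
$$\mu:\mathbb G_m^D\to\mathcal S\times GL_n,\qquad \mu\big((F^\times)^D\big)\subset\Gamma,$$
whose first component is étale at $(1,\dots,1)$. Let $\mathbf J$ be the Zariski closure of its image. It is irreducible of dimension $D$.

By the inverse function theorem, every sufficiently small compact open subgroup $\Gamma_0\subset\Gamma$ lies in $\mu((F^\times)^D)$. Its preimage in $(F^\times)^D$ is open and nonempty, hence Zariski dense. So $\mathbf J$ is the Zariski closure of every such $\Gamma_0$. It follows that $\mathbf J$ is a smooth connected $F$-subgroup normalized by $\Gamma$.

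Now $\Gamma\cap\mathbf J(F)$ is open and normal in $\Gamma\cong\mathbf S(k)$, so it equals $\Gamma$ by (G2). The projection $\mathbf J\to\mathcal S$ has surjective differential and both groups have dimension $D$. It is therefore an étale isogeny, with finite central kernel. Thus $\mathbf J(F)=\Gamma\times C$ with $C$ finite.

The second projection extends $\rho'$. Let $\theta$ be the composite
$$\mathbf J(\bar k)\to\mathcal S(\bar k)=\mathbf S(k\otimes_F\bar k)\to\mathbf S(\bar k).$$
The last map is reduction modulo a nilpotent ideal, so $\theta$ has solvable kernel. Finally, transport $\mathbf J$ along the isomorphism $F\to k$, $x\mapsto x^{1/p^e}$. This turns $\rho'$ back into $\rho$. ∎

**Proposition 6.2.** *Let a base $S$ act continuously and affinely on a torsor $Y$ under an active module $W$. Then all orbits are locally closed. Each stabilizer $S_y$ has a closed normal layered subgroup $M$ with amenable quotient, whose base $S'$ satisfies:*

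1. *Every active $S$-module has a finite filtration by closed $M$-submodules whose factors are trivial or active $S'$-modules.*
2. *$\dim S'\le\dim S$. If equality holds, then $M=S'$ and every active $S$-module is active as an $S'$-module.*

*Proof.* Regard $W$ as a tame representation. After choosing an origin, the action is $w\mapsto gw+c(g)$ for a continuous cocycle $c$. The representation
$$g(w,t)=(gw+t\,c(g),\,t)$$
on $W\oplus k$ is tame, and $Y$ is the hyperplane $t=1$. Apply Proposition 6.1. The $\mathbf J(k)$-orbits are locally closed by (G1). The orbits of the open subgroup $\mathbf S(k)$ are open in them, hence locally closed.

Apply Proposition 5.1 to the stabilizer scheme $\mathbf J_y$, obtaining a group $M_1$. It has no nontrivial continuous finite quotient, so $M_1\subset\mathbf S(k)_y$. Let $M$ be its image in $S=\mathbf S(k)/Z$.

The central group $M_1\cap Z$ has order prime to $p$, so it meets the kernel of $M_1$ trivially. Thus $M$ is layered with the same layers, and its base $S'$ is a central quotient of the base of $M_1$. Also $M$ is closed and normal in $S_y$, with amenable quotient.

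Tame representations of $S$ pull back under $\theta$ to tame representations of $\mathbf J_y(k)$. Proposition 5.1(1) and Lemma 3.2 give (1).

By Proposition 5.1(2),
$$\dim S'=s(\overline{M_1})=s\big(\theta(\overline{M_1})\big)\le\dim\mathbf S.$$
If equality holds, $M_1$ is Zariski dense in $\mathbf S$. The Zariski closure of its kernel is then a normal unipotent subgroup of $\mathbf S(\bar k)$, hence trivial. So $M=S'$. The last assertion follows from Lemma 3.4, Proposition 5.1(1) and Lemma 3.2. ∎

## 7. Three analytic lemmas

An action of $H$ on $\mathbb K$ determines a central extension $\widetilde H$ of $H$ by $\mathbb T$, with a unitary representation $u$ implementing the action and satisfying $u(z)=z$ for $z\in\mathbb T$. Tildes will denote preimages in $\widetilde H$.

Let $V$ be a closed normal abelian subgroup of $H$ of finite exponent. Commutators in $\widetilde V$ define a continuous equivariant homomorphism $\beta:V\to\widehat V$. Put $V_0=\ker\beta$, so that $\widetilde V_0$ is the centre of $\widetilde V$. Let $X$ be the space of characters of $\widetilde V_0$ that restrict to $z\mapsto\bar z$ on $\mathbb T$. It is a torsor under $\widehat{V_0}$, on which $H/V$ acts continuously and affinely.

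**Lemma 7.1 (Mackey step).** *Suppose that $\beta$ has closed image, $H/V$ is exact, the orbits in $X$ are locally closed, and every $H_x/V$ satisfies twisted BC. Then $H$ satisfies BC for the given action on $\mathbb K$.*

*Proof.* Tensoring with $u$ identifies the representations of $\widetilde V$ on which $z\in\mathbb T$ acts by $\bar z$ with the representations of $\mathbb K\rtimes V$. This identification is $H$-equivariant.

Since $\beta$ has closed image, it identifies $V/V_0$ with its dual. By the Stone–von Neumann–Mackey theorem (see [BK]), $\mathbb K\rtimes V$ is type I, and the central character is a continuous bijection from its spectrum to $X$. Twisting one fixed representation by characters of $V$ gives a continuous inverse.

The group $\widehat{V_0}$ has finite exponent, so $X$ is totally disconnected. By (K3), $H/V$ satisfies BC for $\mathbb K\rtimes V$. Preimages of compact subgroups of $H/V$ are amenable, so (K1) and (K2) finish the proof. ∎

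**Lemma 7.2.** *Let $L$ be closed, normal and cocompact in $H$. Let $H$ act on a second countable locally compact Hausdorff space with locally closed $L$-orbits. Then the $H$-orbits are locally closed, and every $H_x/L_x$ is compact.*

*Proof.* Put $O=\overline{Lx}$ and $D=\{g\in H:gO\subset O\}$. Then $D/L$ is a closed subsemigroup of a compact group, hence a subgroup. So $D$ preserves the unique open dense $L$-orbit $Lx$ of $O$. Thus $D=H_xL$, and $H_x/L_x\cong D/L$ is compact.

Suppose $h_nx\to x$. After passing to a subsequence, write $h_n=c_nl_n$ with $l_n\in L$ and $c_n\to c$. Then $l_nx\to c^{-1}x$, so $c^{-1}\in D$. Hence $c^{-1}x=lx$ for some $l\in L$. Since $Lx\cong L/L_x$, we get $l_nL_x\to lL_x$, and so $h_nH_x\to clH_x=H_x$. Therefore $H/H_x\to Hx$ is a homeomorphism, and Glimm's theorem applies. ∎

**Lemma 7.3.** *If a base $S$ is closed, normal and cocompact in $H$, then $H$ satisfies twisted BC.*

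*Proof.* The building of each simple factor of $\mathbf S$ is determined by its topological group of points [T, §3]. Vertices correspond to maximal compact subgroups. Iwahori subgroups are the normalizers of maximal pro-$p$ subgroups. Vertices span a simplex exactly when their stabilizers contain a common Iwahori subgroup. These descriptions survive division by the centre.

Normalize the metrics so that the chambers of each factor have diameter one. Conjugation by $H$ permutes the simple factors of $S/Z(S)$, so it gives an isometric action on the building of $\mathbf S$. Vertex stabilizers are closed of countable index, hence open, so the action is continuous. It is proper because the cocompact subgroup $S$ acts properly.

Let $\widetilde H$ be a central extension of $H$ by $\mathbb T$. It is unimodular, since $\widetilde S$ is a cocompact normal unimodular subgroup. Let $K\subset\widetilde H$ be the stabilizer of a special vertex. By the Iwasawa decomposition, $K\cap\widetilde S$ acts transitively on the compact space $\Omega$ of chambers at infinity. Give $\Omega$ its $K$-invariant probability measure. Let $\sigma$ be the quasi-regular representation of $\widetilde H$ on $L^2(\Omega)$, and put
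$$\phi(g)=\langle\sigma(g)1,1\rangle.$$
This function is continuous, positive, symmetric and $K$-bi-invariant. It satisfies the integral identity in (K4), because the $K$-fixed vectors are the constants.

On $\widetilde S$, $\phi$ is Harish-Chandra's function $\Xi$, and $\Xi(1+\ell)^{-t}$ is square integrable for large $t$ [W, Lemme II.1.5]. The group $\widetilde H$ is a finite union of open sets $\widetilde Sg_jK$. On each of them,
$$\phi(sg_j\kappa)\le\|\sigma(g_j)1\|_\infty\,\Xi(s),\qquad|\ell(sg_j\kappa)-\ell(s)|\le\ell(g_j).$$
So $\phi(1+\ell)^{-t}\in L^2(\widetilde H)$ for large $t$. Now apply (K4) and (K5). ∎

## 8. The main induction

**Theorem 8.1.** *If $L$ is layered and $L\preceq H$, then $H$ satisfies twisted BC.*

*Proof.* We induct on the complexity $(d,h)$ of $L$. None of the reductions below increases it.

**Step 1: reduction to a compact quotient.** By Lemma 4.2, we may assume that $L$ is topologically perfect and normal in $H$, with amenable quotient. By (K1) and (K2), it suffices to treat the preimages of compact subgroups of $H/L$. So assume that $H/L$ is compact.

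**Step 2: removal of the centre.** Put $A=N\cap Z(L)$, a closed normal abelian subgroup of $H$ of finite exponent. Fix an action of $H$ on $\mathbb K$. Commutators in $\widetilde H$ give a continuous bicharacter $L\times A\to\mathbb T$, which is trivial because $L$ is topologically perfect.

Apply the construction of §7 to $A$. Then $\beta=0$ and $L$ acts trivially on $X$, so the $H$-orbits are compact. By Lemma 7.1, it suffices to prove twisted BC for each $H_x/A$. This group contains the topologically perfect layered group $L/A$ as a cocompact normal subgroup.

If $n\in N$ is central modulo $A$, then $l\mapsto[n,l]$ is a continuous homomorphism $L\to A$. It is trivial, so $n\in A$. Replacing $(H,L)$ by $(H_x/A,L/A)$, we may thus also assume that $N\cap Z(L)=1$.

If now $N=1$, Lemma 7.3 finishes the proof.

**Step 3: removal of an active layer.** Otherwise, take $V$ from Lemma 4.3. It is normal in $H$. Fix any action of $H$ on $\mathbb K$, and form $\beta$, $V_0$ and $X$ for this $V$. By Lemma 3.3, $\beta$ has closed image and $W=\widehat{V_0}$ is active.

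The group $N$ centralizes $V$. It therefore acts on the $W$-torsor $X$ by translations, through a continuous $L$-equivariant homomorphism $\tau:N\to W$. By Lemma 3.3(1), $\tau(N)$ is closed and $W/\tau(N)$ is active. So $S$ acts continuously and affinely on
$$Y=X/\tau(N),$$
and Proposition 6.2 applies.

The $L$-orbits in $X$ are the preimages of the $S$-orbits in $Y$, so they are locally closed. By Lemma 7.2, the $H$-orbits are locally closed and each $H_x/L_x$ is compact. By Lemma 7.1, it remains to prove twisted BC for each $H_x/V$.

**Step 4: the complexity drops.** Let $y\in Y$ be the image of $x$. Put $B=\ker\tau$. This is a closed normal subgroup of $L$ containing $V$, and there is an exact sequence
$$1\to B/V\to L_x/V\to S_y\to1.$$
Let $M\subset S_y$, with base $S'$, be given by Proposition 6.2. Let $L'$ be its preimage in $L_x/V$. Then
$$L'\preceq L_x/V\preceq H_x/V.$$

Apply Lemma 4.1(1) inside $L/V$. It gives a series for $B/V$ whose factors are trivial or active $S$-modules, with at most $h-1$ of them nontrivial. Refine the active factors using Proposition 6.2(1), and continue the series with the preimages of the series of $M$. This makes $L'$ a layered group with base $S'$.

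If $\dim S'<d$, its complexity is smaller than $(d,h)$. If $\dim S'=d$, Proposition 6.2(2) shows that no refinement is needed and that $M$ contributes no layers. The complexity is then at most $(d,h-1)$.

In both cases $H_x/V$ satisfies twisted BC by induction. ∎

**Proof of Theorem A.** Let $\mathbf G_1$ be the identity component of the Zariski closure of $\mathbf G(k)$. It is smooth and connected, and its derived group $\mathbf G_2$ is affine by Chevalley's theorem over $\bar k$. Proposition 5.1 gives a layered group $M$ with
$$M\preceq\mathbf G_2(k)\preceq\mathbf G_1(k)\preceq\mathbf G(k).$$
Theorem 8.1 now gives both assertions. ∎

**Proof of Corollary B.**

(1) Combine Theorem A with the characteristic zero theorem of [CEN].

(2) The group $\mathbf G(\mathbb A)$ is an increasing union of open subgroups $\prod_{v\in\Sigma}\mathbf G(F_v)\times C_\Sigma$, where $\Sigma$ is a finite set of places and $C_\Sigma$ is compact. Each completion $F_v$ is isomorphic to a finite extension of $k=\mathbb F_p((t))$. By Weil restriction, the finite product is the group of points of a single algebraic $k$-group. So each of these open subgroups satisfies twisted BC by Theorem A. Finally, BC for a given coefficient algebra passes to increasing unions of open subgroups [BMP, Thm. 1.1].

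(3) The group $\mathbf G(k)$ is exact, and its orbits in the totally disconnected space $\mathbf X(k)$ are locally closed by (G1). The stabilizers are the $k$-points of subgroup schemes, so they satisfy twisted BC by Theorem A. Apply (K3). ∎
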